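\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}
\def\RR{\mathbb R}
\def\CC{\mathbb C}
\def\DD{\mathbb D}
\def\TT{\mathbb T}
\def\W{\mathcal W}
\def\Om{\Omega}
\def\Ga{\Gamma}
\def\Si{\Sigma}
\def\om{\omega}
\def\ep{\varepsilon}
\def\ze{\zeta}
\def\ov{\overline}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\re}{Re}
\newcommand{\step}[2]{\par\medskip\noindent{\it #1 step:} #2\par\smallskip\noindent}
\newcommand{\pf}[1]{\par\medskip\noindent{\bf Proof of #1.}}
\def\cqfd{\hfill$\Box$\par\medskip}

\title{Determination of an inclusion\\ from a single electric field}
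\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The inverse conductivity problem with one measurement asks whether an inclusion $D$ of known conductivity $k\neq1$ is determined by the Cauchy data of one non-constant solution of $\Div\big((1+(k-1)1_D)\nabla u\big)=0$. We prove that in every dimension the answer is positive among the inclusions to which no trajectory of the gradient flow of $u$ returns. We then prove that in the plane the answer is negative in general: for every $k$ and every applied voltage or current, there are two distinct simply connected inclusions with real-analytic boundaries which give the same measurement. As examples of the first result we obtain, in any dimension, uniqueness for uniformly convex inclusions of weak contrast and local uniqueness near a ball for any contrast.
\end{abstract}

\section{Introduction}
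In electrical prospecting and in nondestructive testing one tries to locate a foreign body inside a conductor from the voltage and the current at the surface. In the simplest model the conductor $\Om\subset\RR^d$ has conductivity $1$, the inclusion $D$ has a known conductivity $k>0$, $k\neq1$, and the potential satisfies
\begin{equation}\label{eq}
\Div(\sigma\nabla u)=0\quad\mbox{in }\Om,\qquad \sigma=1+(k-1)1_D.
\end{equation}
Isakov \cite{Isa1} proved that the Cauchy data of all the solutions determine a Lipschitz inclusion with connected complement. The \emph{inverse conductivity problem with one measurement}, studied since the 1980s (see \cite{FI} and \cite[Chapter~4]{Isa3}), asks whether the Cauchy data of a single non-constant solution are enough. In a uniform field a ring cannot be told from a suitable concentric disk, so the question is asked for inclusions without holes.

Uniqueness has been obtained, under various conditions, for convex polyhedra \cite{FI,BFS} and for disks and balls \cite{IP,KS}. General polygons are determined by two suitable measurements \cite{Seo}. Other results rely on the lack of analyticity of the interface \cite{AI}. For general smooth shapes, local uniqueness is known in the plane \cite{BFI,AIP}. As far as we know, global uniqueness has remained open for simply connected planar inclusions, and for $d\geq3$ uniqueness was not known in any open set of shapes. The purpose of this paper is to settle the planar question, and to give a geometric condition which ensures uniqueness in every dimension.

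We start from the method used by Briane \cite{Bri}, after Briane, Milton and Treibergs \cite{BMT}, to build a conductivity from a given electric field. Along the gradient flow
\begin{equation}\label{flow}
\partial_tX(t,x)=\nabla u\big(X(t,x)\big),\qquad X(0,x)=x,
\end{equation}
the ratio $\sigma(x)/\sigma(X(t,x))$ equals the Jacobian $\exp\big(\int_0^t\Delta u(X(s,x))\,ds\big)$, so that each tube of trajectories carries a constant current. For a piecewise regular field, \cite{Bri} transports this current from the inflow to the outflow boundary of each piece, and passes it to the next piece by continuity of the flux.

In Section~\ref{s.uni} we use this transport to compare two inclusions. We prove (see Theorem~\ref{thm.uni}) that one measurement determines $D$ in the class defined by the condition
\begin{equation}\label{noreturn}
\mbox{no trajectory of \eqref{flow} leaves $\ov D$ and comes back to it.}
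\end{equation}
The flow carries the current through the hidden part of each interface onto the visible part of the other one. Kato's inequality gives an estimate in the opposite direction, and equality is shown to force the two inclusions to agree.

In Section~\ref{s.non} we show that simple connectedness cannot replace \eqref{noreturn}. For $d=2$, for any $k\neq1$ and any non-trivial boundary datum, we construct (see Theorem~\ref{thm.non}) two distinct inclusions, each bounded by one analytic Jordan curve, with the same Cauchy data. As in \cite{Bri}, the field is chosen first and the medium is built afterwards, one interface at a time. This gives two inclusions with holes. We then open the holes by cutting thin channels in the coordinates attached to the flow, namely the potential and the stream function. Each cut is compensated exactly by moving the boundary of the other inclusion.

Section~\ref{s.exa} gives two families of inclusions which satisfy \eqref{noreturn} in any dimension. We do not decide whether all convex inclusions are determined for every $k$, nor whether two measurements suffice, and our counterexample is two-dimensional.

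\subsubsection*{Notation}
\begin{itemize}
\item $\Om$ is a bounded Lipschitz domain of $\RR^d$, $d\geq2$, with connected boundary.
\item An \emph{inclusion} is an open set $D$ of class $C^{2,\alpha}$, $0<\alpha<1$, with $\ov D\subset\Om$. Its outer normal is $\nu$. Integrals over hypersurfaces are taken with respect to the surface measure $dS$.
\item $\kappa:=1-1/k$, $\mu:=(k-1)/(k+1)$, $t^-:=\max(-t,0)$ and $\sgn0:=0$.
\item $\DD$ and $\TT$ are the unit disk and the unit circle of $\CC$. The two components of the complement of a Jordan curve $\Ga$ are $\Int\Ga$ and $\Ext\Ga$.
\item A subset of $\CC$ is \emph{symmetric} if it is invariant under $z\mapsto\bar z$. A function is \emph{symmetric} if $f(\bar z)=\ov{f(z)}$.
\end{itemize}

\section{Case where no trajectory returns to the inclusion}\label{s.uni}
A solution $u\in H^1(\Om)$ of \eqref{eq} is continuous in $\Om$ and harmonic off $\partial D$. Its restrictions $u^i$ to $D$ and $u^e$ to $\Om\setminus\ov D$ are of class $C^{2,\alpha}$ up to $\partial D$ (see \cite[Chapter~3, \S16]{LU}). The current through the interface is $j:=\partial_\nu u^e=k\,\partial_\nu u^i$, and
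\begin{equation}\label{layer}
\Delta u=\kappa\,j\,dS_{|\partial D}\quad\mbox{in }\Om.
\end{equation}
Since $\partial\Om$ is connected, each component of $\partial D$ bounds a subset of $\Om$. The integral of $j$ over such a component is therefore zero.

\begin{Def}
The inclusion $D$ is \emph{$\nabla u$-convex} if there is no solution $X:[0,T]\to\Om\setminus D$ of $X'=\nabla u^e(X)$, with $T>0$, such that $X(0),X(T)\in\partial D$ and $X(t)\notin\ov D$ for $0<t<T$.
\end{Def}

\begin{Thm}\label{thm.uni}
For $i=1,2$, let $u_i\in H^1(\Om)$ be a non-constant solution of \eqref{eq} associated with a $\nabla u_i$-convex inclusion $D_i$. If $u_1=u_2$ and $\partial_\nu u_1=\partial_\nu u_2$ on $\partial\Om$, then $D_1=D_2$.
\end{Thm}

\begin{Rem}
The inclusions need not be connected or close to each other. In the limit $k\to1$ with a uniform field, the problem becomes the inverse problem for the Newtonian potential, and $\nabla u$-convexity becomes convexity in one direction. Uniqueness is then classical, by Novikov's method of comparing the outer and inner parts of the two boundaries (see \cite[Chapter~3]{Isa2}). Our proof is a nonlinear version of that comparison.
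\end{Rem}

\pf{Theorem~\ref{thm.uni}}
Let $U$ be the component of $\Om\setminus(\ov{D_1}\cup\ov{D_2})$ adjacent to $\partial\Om$, and let $\Si:=\partial U\cap\Om$. By uniqueness in the Cauchy problem, $w:=u_1-u_2$ vanishes in $U$. Hence $w$ is Lipschitz with compact support, and
\begin{equation}\label{onSi}
w=0\quad\mbox{and}\quad\nabla u_1^e=\nabla u_2^e\quad\mbox{on }\Si.
\end{equation}
The compact set $\Si$ is the disjoint union of
\[
\Si_1:=\Si\setminus\partial D_2,\qquad\Si_2:=\Si\setminus\partial D_1,\qquad\Si_0:=\Si\cap\partial D_1\cap\partial D_2.
\]
For $i=1,2$ the set $\Si_i$ is relatively open in $\partial D_i$, and near each of its points $U$ is the outer side of $\partial D_i$. The flow enters through the following lemma, which is proved at the end of the section.

\begin{Lem}\label{lem.flux}
We have
\begin{equation}\label{flux}
\int_{\partial D_1\setminus\Si}|j_1|\leq\int_{\Si_2}|j_2|,
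\end{equation}
and the inequality is strict if $j_1j_2<0$ at some point of $\Si_0$. The same holds with the indices exchanged.
\end{Lem}

The rest of the proof has three steps.

\step{First}{The function $|w|$ is superharmonic in $D_1\cup D_2$.}
By \eqref{layer}, $\Delta w$ is the measure $m:=\kappa\,(j_1\,dS_{|\partial D_1}-j_2\,dS_{|\partial D_2})$. For $\beta(t):=(t^2+\ep^2)^{1/2}$ we have $\Delta\beta(w)=\beta'(w)\,m+\beta''(w)|\nabla w|^2$. Letting $\ep\to0$ we get Kato's inequality
\[
\Delta|w|=\sgn(w)\,m+\lambda,\qquad\mbox{with $\lambda$ a non-negative measure.}
\]
Near a point of $\Si_i$ at which $j_i\neq0$, the function $w$ is zero on the outer side and has a constant sign on the inner side. Thus $\lambda=|\kappa j_i|\,dS$ near this point. Since $\Delta|w|$ has total mass zero, \eqref{onSi} and Lemma~\ref{lem.flux} give
\begin{equation}\label{chain}
\begin{aligned}
\lambda(\Om)=-\int\sgn(w)\,dm&\leq|m|(\{w\neq0\})\leq|\kappa|\sum_{i=1}^2\int_{\partial D_i\setminus\Si}|j_i|\\
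&\leq|\kappa|\sum_{i=1}^2\int_{\Si_i}|j_i|\leq\lambda(\Si).
\end{aligned}
\end{equation}
All these inequalities are therefore equalities. So $\lambda$ is carried by $\Si$ and $\sgn(w)\,m\leq0$, which shows that $|w|$ is superharmonic in $D_1\cup D_2$. Moreover, by the strict case of Lemma~\ref{lem.flux},
\begin{equation}\label{sign}
j_1j_2\geq0\quad\mbox{on }\Si_0.
\end{equation}

\step{Second}{Equality of the potentials.}
We claim that $j_1=0$ on $\Si_1$. Otherwise, after changing $(u_1,u_2)$ into $(-u_1,-u_2)$ if necessary, there is a component $\Ga$ of $\partial D_1$ such that $C:=\Ga\cap\Si_1\cap\{j_1>0\}$ is not empty. The set $C$ is open in $\Ga$, and $C\neq\Ga$ because $\int_\Ga j_1=0$. Let $x_0\in\ov C\setminus C$. Then $x_0\in\Si$.

Let $D'$ be the component of $D_1$ adjacent to $\Ga$. We have $w/\kappa>0$ in $D'$ near $C$. By the first step, the strong minimum principle and Hopf's lemma, there is $\delta>0$ such that $w/\kappa\geq\delta\dist(\cdot,\partial D')$ in $D'$.

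Let $p$ be the common value of $\nabla u_1^e$ and $\nabla u_2^e$ at $x_0$, and evaluate $\nu_i$ and $j_i=p\cdot\nu_i$ at $x_0$. The interior gradient of $u_i$ at $x_0$ is $p-\kappa j_i\nu_i$. Hence $w(x_0+y)/\kappa=\ell(y)+o(|y|)$, where
\[
\ell(y):=j_1\,(y\cdot\nu_1)^--j_2\,(y\cdot\nu_2)^-
\]
and the last term is absent if $x_0\notin\partial D_2$. It follows that
\begin{equation}\label{hopf}
\ell(y)\geq\delta\,|y\cdot\nu_1|\quad\mbox{whenever }y\cdot\nu_1\leq0.
\end{equation}
There are four cases.
\begin{itemize}
\item If $x_0\in\Si_1$, then $j_1(x_0)=0$ since $x_0\in\ov C\setminus C$. So $\ell=0$, against \eqref{hopf}.
\item If $x_0\in\Si_0$ and $\nu_2=\nu_1$, then $j_2=j_1$ and again $\ell=0$.
\item If $x_0\in\Si_0$ and $\nu_2=-\nu_1$, then $j_1>0$ by \eqref{hopf} and $j_2=-j_1$, against \eqref{sign}.
\item Let $x_0\in\Si_0$ with $\nu_1,\nu_2$ independent. Taking $y\cdot\nu_1<0<y\cdot\nu_2$ in \eqref{hopf} gives $j_1>0$, and taking $y\cdot\nu_2<0=y\cdot\nu_1$ gives $j_2\leq0$. The component of $D_2$ adjacent to $x_0$ meets $D'$, so $|w|$ is positive in it too. Hopf's lemma in this component, used in a direction with $y\cdot\nu_2<0<y\cdot\nu_1$, gives $j_2\neq0$. This contradicts \eqref{sign}.
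\end{itemize}
The claim is proved, and likewise $j_2=0$ on $\Si_2$. Every term of \eqref{chain} is thus zero. So $\Delta|w|=0$ in $\Om$, and $w=0$.

\step{Third}{Equality of the inclusions.}
Set $u:=u_1=u_2$ and $Q:=D_1\setminus\ov{D_2}$. The set $Q$ has finite perimeter. Up to a negligible set, its reduced boundary consists of $\partial D_1\setminus\ov{D_2}$, of $\partial D_2\cap D_1$, and of the part of $\partial D_1\cap\partial D_2$ where $\nu_1=-\nu_2$ (see \cite[Theorem~16.3]{Mag}). Since $m=0$, we have $j_1=0$ on the first set, $j_2=0$ on the second, and $j_1=j_2$ a.e.\ on the third. On the third set the one-sided derivative of $u$ in the direction $\nu_1$ equals both $j_1$ and $-j_2/k$, so $j_1=0$ a.e.\ there as well.

The Gauss--Green formula for $u\nabla u\in C^1(\ov{D_1})$ now gives $\int_Q|\nabla u|^2=0$. If $Q$ were not empty, $u$ would be constant in an open set. By analyticity and by uniqueness in the Cauchy problem across $\partial D_1$, it would then be constant in $\Om$. Hence $D_1\subset\ov{D_2}$, that is $D_1\subset D_2$. Exchanging the indices completes the proof.\cqfd

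\pf{Lemma~\ref{lem.flux}}
Let $I$ be the relatively open set of the points $x\in\partial D_1\setminus\Si$ with $j_1(x)\neq0$. For $x\in I$ we follow the flow $X(t,x)$ of $\nabla u_1^e$, forward if $j_1(x)>0$ and backward if $j_1(x)<0$, for the maximal time $T(x)$ that it spends in $\Om\setminus\ov{D_1}$. The set
\[
O:=\big\{(t,x):x\in I,\ 0<t\sgn j_1(x)<T(x)\big\}
\]
is open. The $C^1$ map $X$ is injective on $O$, because $u_1$ increases along the trajectories and no trajectory has both ends on $\partial D_1$. As $\Delta u_1^e=0$, the Jacobian of $X$ is $|j_1(x)|$. Hence $\int_I|j_1|\,T\leq|\Om|$, and $T(x)$ is finite for a.e.\ $x\in I$.

For such a point $x$ the trajectory cannot stay in the compact set $\Om\setminus U$, since it would then end on $\partial D_1$. Its first point in $\ov U$ lies in $\Si\setminus\partial D_1=\Si_2$. Let $\Si_2'$ be the set of these first points.

Define the $C^1$ map $\pi:\Si_2\cap X(O)\to I$ by $\pi(X(t,x)):=x$. The pull-back by $X$ of the flux form of $\nabla u_1$ is $j_1(x)\,dS(x)$. Therefore the Jacobian $J\pi$ of $\pi$ satisfies
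\[
|j_1\circ\pi|\,J\pi=|\nabla u_1\cdot\nu_2|=|j_2|,
\]
where the last equality comes from \eqref{onSi}. Since $\pi(\Si_2')$ has full measure in $I$, the area formula gives
\begin{equation}\label{area}
\int_I|j_1|\leq\int_V|j_2|\quad\mbox{for any relatively open set $V$ with }\Si_2'\subset V\subset\Si_2.
\end{equation}
This proves \eqref{flux}.

Now let $x_0\in\Si_0$ satisfy $j_1j_2<0$. We may assume that $p\cdot\nu_1>0>p\cdot\nu_2$ at $x_0$, where $p:=\nabla u_1^e(x_0)$. Starting from a point of $U$ close to $x_0$ and moving in the direction $p$, one moves away from $D_1$ and soon meets $\partial D_2$. So $\Si_2$ has points arbitrarily close to $x_0$.

Let $y\in\Si_2$ be close to $x_0$. Then $j_2(y)<0$, and the trajectory of $\nabla u_1^e$ through $y$ reaches $\partial D_1$ in a short negative time. By $\nabla u_1$-convexity, $y$ can be reached from $I$ only by a forward trajectory. Such a trajectory is already in $U$ just before $y$, since $j_2(y)<0$. Thus $y\notin\Si_2'$. We can therefore take for $V$ in \eqref{area} the set $\Si_2$ minus a small closed ball centered at $x_0$, and \eqref{flux} is strict.\cqfd

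\section{Case where the inclusion is only simply connected}\label{s.non}
In this section $d=2$, and $\RR^2$ is identified with $\CC$.

\begin{Thm}\label{thm.non}
Let $k>0$, $k\neq1$, and let $\Om'\subset\Om$ be an open disk. Prescribe on $\partial\Om$ either a non-constant voltage in $H^{1/2}(\partial\Om)$, or a non-zero current of zero mean in $H^{-1/2}(\partial\Om)$. Then there exist two distinct inclusions contained in $\Om'$, each bounded by one real-analytic Jordan curve, such that the corresponding solutions of \eqref{eq} agree in $\Om\setminus\Om'$ and have the same Cauchy data on $\partial\Om$.
\end{Thm}

\begin{Rem}
When the current is prescribed, the solutions are understood with a common normalization. The two inclusions depend on the boundary datum. So there is no conflict with \cite{Ran}, where the datum is drawn at random once a model class is fixed.
\end{Rem}

\begin{Rem}
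The linearization of the problem at $k=1$, in a uniform field, is the problem of complex moments. For that problem Sakai \cite{Sak} found two distinct Jordan domains, with piecewise smooth boundaries, having the same data. The moments are additive in the domain, so one may add or remove a common part. This is not possible for equation \eqref{eq}.
\end{Rem}

\subsection{Coordinates attached to the flow}
We use the following classical result (see \cite[Chapters~5 and~6]{AIM}). If $a,b$ are measurable with compact support and $|a|+|b|\leq|\mu|<1$, then the equation $\bar\partial F=a\,\partial F+b\,\ov{\partial F}$ has a unique solution in $H^1_{\rm loc}(\CC)$ with $F(z)=z+O(1/z)$ at infinity. This \emph{principal solution} is a quasiconformal homeomorphism of $\CC$. It tends uniformly to the identity when the set $\{|a|+|b|\neq0\}$ stays in a fixed disk and its area tends to $0$.

For a bounded open set $A$, let $F_A=u+iv$ be the principal solution of
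\[
\bar\partial F=-\mu\,1_A\,\ov{\partial F}.
\]
Then $u$ is the potential of the inclusion $A$ in a uniform field, and the level lines of the stream function $v$ are the trajectories of \eqref{flow}. By uniqueness, $F_A$ is symmetric if $A$ is. If $A$ is bounded by finitely many disjoint analytic Jordan curves, then $F_A$ is the only continuous and piecewise smooth function $F$ such that
\begin{equation}\label{glue}
F=z+O(1/z),\qquad F\mbox{ is holomorphic off }\ov A,\qquad F+\mu\ov F\mbox{ is holomorphic in }A.
\end{equation}
Note that $H=F+\mu\ov F$ is equivalent to $(1-\mu^2)F=H-\mu\ov H$.

The first lemma says that if some material is removed in the coordinates $(u,v)$, then the remaining material is only moved by a conformal map. It is a form of the Stoilow factorization.

\begin{Lem}\label{lem.cut}
Let $A'\subset A$ be bounded symmetric open sets. There is a symmetric quasiconformal homeomorphism $\chi$ of $\CC$, conformal in $A'$, such that $F_A=F_{\chi(A')}\circ\chi$. For fixed $A$, the map $\chi$ tends uniformly to the identity as $|A\setminus A'|\to0$.
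\end{Lem}

\pf{Lemma~\ref{lem.cut}}
Let $\chi$ be the principal solution associated with $a=1_{A\setminus A'}\,\bar\partial F_A/\partial F_A$ and $b=0$. Almost everywhere outside $A'$, the maps $\chi$ and $F_A$ have the same Beltrami coefficient. So the quasiconformal map $F:=F_A\circ\chi^{-1}$ satisfies $\bar\partial F=0$ a.e.\ outside $\chi(A')$. In $\chi(A')$ the function $F+\mu\ov F$ is holomorphic, since $\chi$ is conformal in $A'$. Hence $F=F_{\chi(A')}$.\cqfd

\subsection{Moving an interface and opening a hole}
Let $\W$ be the Banach algebra of the functions $\sum a_n\ze^n$ on $\TT$ with $\sum(1+|n|)|a_n|<\infty$. Let $\Pi_+$ and $\Pi_-$ be the projections onto the subspaces $\W_+$ and $\W_-$ spanned by the powers $n\geq0$ and $n<0$. Symmetric elements of $\W$ are those with real coefficients.

For $f,P$ holomorphic near a Jordan curve $\Ga$, we say that $(\Ga,f,P)$ is \emph{$\mu$-balanced} if
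\begin{equation}\label{bal}
f+\mu\ov f=h+P\quad\mbox{on }\Ga,
\end{equation}
for some $h$ holomorphic in $\Int\Ga$ and continuous up to $\Ga$. The next lemma is a local solvability result of the kind studied in \cite{Che}. As in \cite{BFI,AIP}, the linearized equation is a Riemann--Hilbert problem.

\begin{Lem}\label{lem.move}
Let $\Ga$ be a symmetric analytic Jordan curve, and let $\om:\DD\to\Int\Ga$ be a symmetric conformal map. Let $f,P$ be symmetric, bounded and holomorphic in a symmetric neighborhood $N$ of $\Ga$. Assume that $(\Ga,f,P)$ is $\mu$-balanced, and that $f'$ does not vanish on $\Ga$ and has winding number zero along $\Ga$.

Then, for all symmetric holomorphic $(\tilde f,\tilde P)$ close enough to $(f,P)$ in $L^\infty(N)$, there is a symmetric conformal map $\tilde\om$ of $\DD$ onto the interior of an analytic Jordan curve $\tilde\Ga$, such that $(\tilde\Ga,\tilde f,\tilde P)$ is $\mu$-balanced. The elements $\tilde\om$ and $\tilde h\circ\tilde\om$ of $\W_+$ are $C^1$ functions of $(\tilde f,\tilde P)$, equal to $\om$ and $h\circ\om$ at $(f,P)$. The same holds with $-\mu$ in place of $\mu$.
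\end{Lem}

\pf{Lemma~\ref{lem.move}}
We work in the real spaces of symmetric functions, and look for $\tilde\om\in\om+\ze\W_+$ such that
\begin{equation}\label{ift}
\Pi_-\big[(\tilde f-\tilde P)\circ\tilde\om+\mu\,\ov{\tilde f\circ\tilde\om}\,\big]=0.
\end{equation}
By Wiener's lemma and Cauchy's formula on a fixed contour in $N$, the left-hand side is a smooth function of $(\tilde\om,\tilde f,\tilde P)$. Its derivative with respect to $\tilde\om$ at $(\om,f,P)$ is
\[
L\eta=\Pi_-\big[(f'-P')(\om)\,\eta\big]+\mu\,\Pi_-\big[\,\ov{f'(\om)\,\eta}\,\big].
\]
The first term is compact, as one sees by approximating $(f'-P')(\om)$ by trigonometric polynomials. Up to conjugation the second one is a Toeplitz operator. It is invertible from $\ze\W_+$ onto $\W_-$, because the winding condition gives a factorization $f'(\om)=e^{c_+}e^{c_-}$ with $c_\pm\in\W_\pm$. So $L$ is a Fredholm operator of index zero.

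Set $n:=\ze\om'(\ze)$. The function $h$ is analytic up to $\Ga$, and differentiating \eqref{bal} along $\Ga$ gives $(f'-P'-h')(\om)\,n=\mu\,\ov{f'(\om)\,n}$. Since $h'(\om)\,\eta\in\W_+$, it follows that
\begin{equation}\label{lin}
L\eta=2\mu\,\Pi_-\big[\,\ov{f'(\om)\,n}\;V\big],\qquad V:=\re(\eta/n).
\end{equation}
The right-hand side determines the real function $V$. Indeed, $b:=f'(\om)\,\om'$ has winding number zero, so there is $c\in\W_+$ such that $e^c\,\ov b>0$ on $\TT$. If $\Pi_-[\,\ov{\ze b}\,V]=0$, then the real function $e^c\,\ov b\,V$ belongs to $\ze\W_+$, hence is zero. Finally, if $V=0$ then the holomorphic function $\eta/n$ is an imaginary constant, which is zero by symmetry. Therefore $L$ is invertible, and the implicit function theorem solves \eqref{ift}.

The map $\tilde\om$ is close to $\om$ in $C^1(\ov\DD)$, so it is univalent with non-vanishing derivative on $\ov\DD$. By \eqref{bal}, both $\tilde f\circ\tilde\om$ and its conjugate are boundary values on $\TT$ of functions holomorphic in an annulus $\{r<|\ze|<1\}$. So $\tilde f\circ\tilde\om$ extends holomorphically across $\TT$ by reflection. Since $\tilde f'\neq0$ on $\tilde\Ga$, so does $\tilde\om$.\cqfd

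The third lemma turns an inclusion with holes into an analytic Jordan domain. The point is that the analytic continuation of the exterior field is only slightly changed, however deep it goes into the inclusion.

\begin{Lem}\label{lem.open}
All the sets and functions of this statement are symmetric. Let $A$ be a domain bounded by an outer curve $\Ga$ and by the boundaries of finitely many holes, these curves being disjoint analytic Jordan curves. Let $S\subset\ov{\Int\Ga}$ be a compact set of area zero such that
\[
A_n:=\{z\in A:\dist(z,S)>1/n\}
\]
is a Jordan domain for all large $n$. Let $G\supset\Ext\Ga$ be an open set which meets neither $S$ nor the closed holes, and let $f$ be holomorphic in $G$ with $f=F_A$ in $\Ext\Ga$. Finally, let $E\subset G$ be a closed set with bounded complement, let $K\subset A\setminus S$ be compact, and let $\delta>0$.

Then there exist a domain $D$ bounded by an analytic Jordan curve, and a function $\tilde f$ holomorphic near $E$, such that
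\begin{itemize}
\item[$i)$] $K\subset D\subset\{\dist(\cdot,A)<\delta\}$;
\item[$ii)$] $\tilde f=F_D$ in $E\setminus D$, and $|\tilde f-f|<\delta$ in $E$;
\item[$iii)$] the restriction of $F_D$ to $\CC\setminus D$ extends holomorphically across $\partial D$, and its derivative does not vanish on $\partial D$ and has winding number zero.
\end{itemize}
\end{Lem}

\pf{Lemma~\ref{lem.open}}
Choose a closed neighborhood $E'$ of $E$, and an open set $G'\supset E'$ whose closure lies in $G$. For large $n$ we have $G'\cap A_n=G'\cap A$, so that $f=F_A$ in $G'\setminus A_n$.

Let $\om:\DD\to A_n$ be a symmetric conformal map, extended to a homeomorphism of the closures. The function $p:=(F_A+\mu\ov{F_A})\circ\om$ is holomorphic in $\DD$. Set
\[
p^*(\ze):=\begin{cases}
\ov{p(1/\bar\ze)}&\mbox{if }|\ze|\geq1,\\[1mm]
\mu^{-1}\big(p(\ze)-(1-\mu^2)f(\om(\ze))\big)&\mbox{if }|\ze|\leq1\mbox{ and }\om(\ze)\in G'.
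\end{cases}
\]
The two formulas agree on $\TT$, because $f=F_A$ on $G'\cap\partial A_n$. The domain of $p^*$ is open, and $p^*$ is holomorphic in it by Morera's theorem.

For $r<1$ close to $1$, let $A':=\om(r\DD)$. Define $g$ in $E'$ by $g:=F_A$ in $E'\setminus A'$, and
\[
g(\om(\ze)):=\frac{p(\ze)-\mu\,p^*(\ze/r^2)}{1-\mu^2}\quad\mbox{if }\om(\ze)\in E'\cap\ov{A'}.
\]
This makes sense since $\om^{-1}(E'\cap\ov{A_n})$ is a compact subset of the domain of $p^*$. For $|\ze|=r$ we have $p^*(\ze/r^2)=\ov{p(\ze)}$, so $g$ is continuous. As $r\to1$, $g$ tends to $f$ uniformly in $E'$. In $E'\cap A'$ this follows from the definition of $p^*$, and in $E'\setminus A'$ from the equality $f=F_A$ outside $A_n$.

Let $\chi$ be given by Lemma~\ref{lem.cut}, and set
\[
D:=\chi(A'),\qquad\tilde f:=g\circ\chi^{-1}.
\]
Taking first $n$ large and then $r$ close to $1$, we make $|A\setminus A'|$ as small as we wish, hence $\chi$ uniformly close to the identity. Since $f$ is uniformly continuous in $E'$, this gives $i)$ and $ii)$.

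It remains to check analyticity. The function $F_A+\mu\ov{F_A}$ is injective, hence conformal in $A$. So the restriction of $F_A$ to the analytic curve $\partial A'\subset A$ is an analytic embedding, and extends to a conformal map $\varphi$ near $\partial A'$. Both $\varphi$ and $F_A$ preserve orientation. Therefore the map equal to $F_D$ outside $D$ and to $\varphi\circ\chi^{-1}$ inside $D$ is a homeomorphism near $\partial D$. Its inverse is holomorphic on both sides of the analytic curve $F_A(\partial A')$, hence is conformal. This shows that $\partial D$ is analytic and that $F_D$ extends conformally across it. The derivative has no zero outside $D$ and tends to $1$ at infinity, which gives $iii)$. Finally, near $E$ the function $\tilde f$ is continuous, and holomorphic off $\partial D$, hence holomorphic.\cqfd

\subsection{Construction of the two inclusions}
\pf{Theorem~\ref{thm.non}}
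The proof has four steps. The first three deal with a uniform field in the whole plane.

\step{First}{Two inclusions with holes and with the same exterior field.}
For small $\ep>0$ we choose the field
\[
f_\ep(z):=z-\frac\mu z+\ep\mu\,q(z),\qquad q(z):=\frac1{z-i/2}+\frac1{z+i/2}.
\]
On $\TT$ we have
\[
f_\ep+\mu\ov{f_\ep}=H_1,\qquad H_1(z):=(1-\mu^2)z+\ep\mu\,q(z)+\ep\mu^2q(1/z),
\]
and $H_1$ is holomorphic in $\ov\DD$ except for the poles $\pm i/2$. In particular $(\TT,f_0,0)$ is $\mu$-balanced, and $f_0'=1+\mu/z^2$ has winding number zero on $\TT$. Apply Lemma~\ref{lem.move} with
\[
\tilde f=f_\ep,\qquad\tilde P=P_\ep:=\frac{\ep\mu\,\gamma}{z-1/2},\qquad\gamma:=\frac{4+\mu}{4-\mu}.
\]
We obtain a curve $\Ga=\om_\ep(\TT)$ on which $f_\ep+\mu\ov{f_\ep}=H_2:=h_\ep+P_\ep$, where $h_\ep\to(1-\mu^2)z$ locally uniformly in $\DD$ as $\ep\to0$.

Let us locate $\Ga$. Write $\om_\ep=\ze+\ep\eta+o(\ep)$ and $V:=\re(\eta/\ze)$. Differentiating \eqref{ift} and using \eqref{lin}, we get
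\[
2\,\Pi_-\Big[\frac{1+\mu\ze^2}{\ze}\,V\Big]=\frac{\gamma}{\ze-1/2}-q(\ze).
\]
The Poisson kernel $p_a(\ze):=(1-|a|^2)/|\ze-a|^2$ satisfies $\Pi_-[(1+\mu\ze^2)\,p_a/\ze]=(1+\mu a^2)/(\ze-a)$. Since the equation determines $V$, it follows that
\[
2\,(1-\mu/4)\,V=p_{1/2}-p_{i/2}-p_{-i/2}.
\]
The right-hand side is $3-6/5>0$ at $\ze=1$, and $1/3-6/5<0$ at $\ze=-1$. Hence, for small $\ep$, the two real points of $\Ga$ satisfy
\begin{equation}\label{cross}
-1<\om_\ep(-1)<0\quad\mbox{and}\quad\om_\ep(1)>1.
\end{equation}

Next we replace each pole by a hole. With $r:=(\ep\gamma/(1-\mu^2))^{1/2}$ we have, uniformly near $\TT$,
\[
\frac{H_2(1/2+r\ze)-h_\ep(1/2)}{(1-\mu^2)\,r}\longrightarrow\ze+\frac\mu\ze\qquad\mbox{as }\ep\to0,
\]
and $(\TT,\ze+\mu/\ze,0)$ is $(-\mu)$-balanced. By Lemma~\ref{lem.move} there is a symmetric analytic Jordan domain $B\ni1/2$ such that $(\partial B,H_2,0)$ is $(-\mu)$-balanced. After rescaling, $B$ is $C^1$-close to the unit disk.

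The function $\hat H(z):=-iH_1(iz)$ is symmetric and has the pole $-\ep\mu/(z-1/2)$. Moreover $(H_1-\mu\ov{H_1})(iz)=i(\hat H+\mu\ov{\hat H})(z)$. So the same argument, with $-\mu$ in place of $\mu$, gives a small and nearly circular domain $B_+$ centered at $i/2$ such that $(\partial B_+,H_1,0)$ is $(-\mu)$-balanced. The same is true of its mirror image $B_-$. Set
\[
A_1:=\DD\setminus(\ov{B_+}\cup\ov{B_-}),\qquad A_2:=\Int\Ga\setminus\ov B.
\]
The function $(H_j-\mu\ov{H_j})/(1-\mu^2)$ in $A_j$ is extended continuously by $f_\ep$ beyond the outer curve, and by a holomorphic function in each hole. By \eqref{glue} we conclude that
\[
F_{A_1}=f_\ep\ \mbox{ in }\Ext\TT,\qquad F_{A_2}=f_\ep\ \mbox{ in }\Ext\Ga.
\]

The holes will be opened along the following unions of segments:
\[
S_1:=[3/4,1]\cup[3/4,i/2]\cup[3/4,-i/2],\qquad S_2:=[\om_\ep(-1),1/2].
\]
Thus $S_1$ enters from the right and forks around $B$, while $S_2$ enters from the left and passes between $B_+$ and $B_-$. By \eqref{cross} we can fix $\ep$ so small that
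\begin{equation}\label{geo}
S_1\cup\{|z|\leq4/5\}\subset\Int\Ga,\qquad S_2\cup\ov B\subset A_1\setminus S_1,\qquad \ov{B_\pm}\subset\{|z|<3/4\}.
\end{equation}
We also take $\ep$ small enough for $S_1$ to cross each component of $\partial A_1$ once and transversally, and for $f_\ep'$ on $\Ga$ and $H_2'$ on $\partial B$ to be non-vanishing with winding number zero.

\step{Second}{Opening the holes of $A_1$.}
Apply Lemma~\ref{lem.open} with $A=A_1$, $S=S_1$, $G=\{|z|>4/5\}\setminus S_1$ and $f=f_\ep$. By \eqref{geo} we may take for $E$ a closed neighborhood of $\ov{\Ext\Ga}$, and for $K$ a compact neighborhood of $S_2\cup\ov B$. We get an analytic Jordan domain $D\supset K$ and a function $\tilde f$, as close to $f_\ep$ in $E$ as we wish.

Lemma~\ref{lem.move} applied to $(\Ga,f_\ep,P_\ep)$ gives a curve $\Ga'$ close to $\Ga$ on which $\tilde f+\mu\ov{\tilde f}=\tilde h+P_\ep$, with $\tilde h$ close to $h_\ep$ near $\ov B$. Applied next to $(\partial B,H_2,0)$, it gives a domain $B'\ni1/2$ close to $B$ such that $(\partial B',\tilde h+P_\ep,0)$ is $(-\mu)$-balanced.

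Set $A_2':=\Int\Ga'\setminus\ov{B'}$, and let $S_2'$ be the segment joining the left real point of $\Ga'$ to $1/2$. If $\delta$ is small enough in Lemma~\ref{lem.open}, then $\ov{\Ext\Ga'}$ lies in the interior of $E$, and by \eqref{glue}
\begin{equation}\label{geo2}
F_{A_2'}=\tilde f\ \mbox{ in }\Ext\Ga',\qquad S_2'\cup\ov{B'}\subset K\subset D.
\end{equation}
The domains $D$ and $A_2'$ are now fixed.

\step{Third}{Opening the hole of $A_2'$.}
By Lemma~\ref{lem.open}~$iii)$, the restriction of $F_D$ to the closed set $\CC\setminus D$ extends holomorphically to a neighborhood of this set. The function $\tilde f$ is holomorphic near the closed set $\ov{\Ext\Ga'}$. By Lemma~\ref{lem.open}~$ii)$, the two functions have the same germ at each common point of the two sets. Hence they define a single symmetric holomorphic function $f$ in a symmetric open neighborhood of the union. Let $G$ be this neighborhood minus $S_2'\cup\ov{B'}$. By \eqref{geo2}, $G$ contains both $\Ext\Ga'$ and $\CC\setminus D$.

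Apply Lemma~\ref{lem.open} to $A_2'$, $S_2'$, $G$ and $f$, taking for $E$ a closed neighborhood of $\CC\setminus D$. We get an analytic Jordan domain $D_2$ and a function $\hat f$, equal to $F_{D_2}$ near infinity and as close to $f$ in $E$ as we wish.

The triple $(\partial D,f,0)$ is $\mu$-balanced by \eqref{glue}, and it satisfies the winding condition. So Lemma~\ref{lem.move} gives an analytic Jordan domain $D_1$, close to $D$, such that $(\partial D_1,\hat f,0)$ is $\mu$-balanced. By \eqref{glue} we have $F_{D_1}=\hat f$ outside $D_1$. Therefore, for some $\rho>0$,
\begin{equation}\label{same}
F_{D_1}(z)=F_{D_2}(z)=z+\sum_{n\geq1}c_nz^{-n}\qquad\mbox{for }|z|\geq\rho.
\end{equation}
The point $1/2$ lies in $D$ and at a positive distance from $A_2'$. If the last perturbation is small enough, it thus belongs to $D_1$ and not to $D_2$. Hence $D_1\neq D_2$.

\step{Fourth}{Passage to an arbitrary boundary datum.}
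Let $u_0$ be the harmonic function in $\Om$ with the prescribed datum. It is not constant. After a translation and a dilation of $\Om$, we may assume that $2\ov\DD\subset\Om'$ and that $u_0=u_0(0)+\re h_0$ in $2\DD$, where $h_0$ is univalent and $h_0(0)=0$. No symmetry is required in this step.

Any $P\in\W_-$ extends holomorphically outside $\DD$. Let $r_P$ be the harmonic function in $\Om$ such that $\re P+r_P$ satisfies the homogeneous boundary condition on $\partial\Om$. In the Neumann case $r_P$ exists because $\re P$ has zero total flux, and we normalize it by $r_P(0)=0$. Let $RP$ be the holomorphic function in $2\DD$ with real part $r_P$ which is real at $0$. By interior estimates, $R$ is a bounded real-linear map from $\W_-$ to $\W_+$.

Let $h$ vary in a small closed ball of $\W_+$ centered at $h_0$. Then $h$ is univalent in $\ov\DD$, the set $h(\DD)$ contains a fixed disk centered at $0$, and $1/h$ is bounded in $\W$. Hence, for small $t>0$, the map
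\[
N(h):=\sum_{n\geq1}c_n\,t^{n+1}h^{-n}\in\W
\]
has size and Lipschitz constant $O(t^2)$. By the contraction principle there is a solution of
\[
h=h_0-\Pi_+N(h)+RP,\qquad P:=\Pi_-N(h).
\]
By \eqref{same} this means that $t\,F_{D_j}(h/t)=h_0+P+RP$ on $\TT$, for $j=1,2$. Near $\TT$, the left-hand side is holomorphic on the inner side and the right-hand side on the outer side, so they continue each other. Define
\[
u_j:=\begin{cases}
u_0(0)+t\re F_{D_j}(h/t)&\mbox{in }\DD,\\
u_0+\re P+r_P&\mbox{in }\Om\setminus\DD.
\end{cases}
\]
Equation \eqref{eq} is conformally invariant in the plane. So $u_j$ is the solution with the prescribed datum for the inclusion $h^{-1}(tD_j)\subset\DD$. These two inclusions are distinct analytic Jordan domains, and $u_1=u_2$ outside $\DD$.\cqfd

\section{Examples}\label{s.exa}
We return to an arbitrary dimension $d\geq2$, and write $L:=\nabla u^e\cdot\nabla$. Assume that some $\rho\in C^2(\Om\setminus D)$ is zero on $\partial D$, positive outside $\ov D$, and satisfies
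\begin{equation}\label{crit}
L^2\rho>0\quad\mbox{at every point where }L\rho=0.
\end{equation}
Then $\rho$ has no local maximum along a trajectory, so $D$ is $\nabla u$-convex. In both examples the applied voltage is $u=x_1$ on $\partial\Om$.

\subsection{Example 1}
Let $\Om$ be smooth and let $M>1$. Denote by $\mathcal C_M$ the class of the convex inclusions $D$ such that $\dist(D,\partial\Om)\geq1/M$, the principal curvatures of $\partial D$ are at least $1/M$, and the second fundamental form has $C^{0,\alpha}$ norm at most $M$.

The function $w:=u-x_1$ is harmonic off $\partial D$, vanishes on $\partial\Om$, and satisfies $\partial_\nu w^e-k\,\partial_\nu w^i=(k-1)\,\nu\cdot e_1$ on $\partial D$. For $1/2\leq k\leq2$, the Schauder estimates for the transmission problem \cite[Chapter~3, \S16]{LU} give
\[
\|u^e-x_1\|_{C^2(\ov\Om\setminus D)}\leq c\,|k-1|,
\]
where $c$ depends only on $\Om$, $M$ and $\alpha$. Take $\rho:=\dist(\cdot,D)$. At a point where $L\rho=0$ we have
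\[
L^2\rho=\nabla^2\rho\,(\nabla u,\nabla u)+\nabla^2u\,(\nabla u,\nabla\rho)\geq\frac{|\nabla u|^2}{M+{\rm diam}\,\Om}-c\,|k-1|\,|\nabla u|,
\]
which is positive for $k$ close to $1$. By Theorem~\ref{thm.uni}, there is $\eta=\eta(\Om,M,\alpha)>0$ such that, for $0<|k-1|<\eta$, this one measurement determines $D$ in the whole class $\mathcal C_M$.

\subsection{Example 2}
Let $k\neq1$ be arbitrary, let $\Om$ be the unit ball, and let $D_0$ be the concentric ball of radius $r<1$. Then
\[
u^e=a\,x_1\big(1-s(x)\big),\qquad s(x):=\frac{k-1}{k+d-1}\,\frac{r^d}{|x|^d}\in\Big(-\frac1{d-1},1\Big),
\]
with a constant $a>0$. For $\rho:=|x|-r$ we find $L\rho=a\,(1+(d-1)s)\,x_1/|x|$. This vanishes only on $\{x_1=0\}$, where
\[
L^2\rho=\frac{a^2\,(1+(d-1)s)\,(1-s)}{|x|}>0.
\]
So \eqref{crit} holds in the compact set $\ov\Om\setminus D_0$.

Let $\Psi$ be a diffeomorphism of $\ov\Om$, equal to the identity near $\partial\Om$ and close to it in $C^{2,\alpha}$, and let $u_\Psi$ be the potential of the inclusion $\Psi(D_0)$. By the Schauder estimates, $u_\Psi\circ\Psi$ is close to $u$ in $C^2(\ov\Om\setminus D_0)$. Hence \eqref{crit} still holds for $\Psi(D_0)$, with the function $\rho\circ\Psi^{-1}$. By Theorem~\ref{thm.uni}, any two distinct inclusions in a $C^{2,\alpha}$ neighborhood of $D_0$ produce different boundary currents, in every dimension and for every $k\neq1$.

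\end{document}
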